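\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath}
\usepackage[left=2.4cm, right=2.4cm, top=2.4cm, bottom=3.4cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\mcR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Joint equidistribution of roots to prime moduli]{Joint equidistribution of the roots of cubic and cyclic quartic congruences to prime moduli}
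\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pairs of distinct roots of an irreducible cubic polynomial modulo primes are equidistributed in the two-dimensional torus. We also prove that the roots of a cyclic quartic polynomial, such as the fifth cyclotomic polynomial, are equidistributed modulo primes. Both results have a power saving, and both come from a bound for Weyl sums over the split primes of a Galois number field. For an arbitrary Galois field, we reduce this bound to the statement that one explicit form takes friable values with positive density.
\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a Galois number field of degree $n\geq 2$, with ring of integers $\OO$ and Galois group $G$. We call an ideal $\fa$ \emph{cyclic} if $\OO/\fa$ is additively cyclic. In that case $\OO/\fa=\ZZ/m\ZZ$ with $m=N\fa$, and each $\vartheta\in\OO$ has a residue $\vartheta_\fa \bmod m$, which is a root of the minimal polynomial of $\vartheta$. This is the correspondence between ideals and roots of congruences described in \cite{W1}. We study the Weyl sums
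\begin{equation}\label{eq:weyl}
\sum_{N\fp=p\leq x} e\Big(\frac{\vartheta_\fp}{p}\Big),\qquad e(y)=\mathrm{e}^{2\pi \mathrm{i}y},
\end{equation}
over ideals of prime norm. When $K$ is the splitting field of a polynomial $F$, these sums govern the joint distribution of all the roots of $F$ modulo the primes at which it splits.

Our main result, theorem \ref{thm:main} below, saves a power of $x$ in (\ref{eq:weyl}) for every irrational $\vartheta$ when $G$ is the symmetric group $S_3$ or is cyclic of order $3$ or $4$. In particular, the only constraint on the distribution of the three roots of an irreducible cubic modulo primes is the one imposed by their sum.

That (\ref{eq:weyl}) should be $o(x/\log x)$ for every Galois field is a conjecture, forms of which are due to Hrushovski \cite{Hr} and Kitaoka \cite{Ki}; see also the discussion in \cite{KS}. The only case we know of in the literature is that of quadratic $\vartheta$. In higher degree Hooley \cite{Ho2} proved equidistribution over all moduli, saving a power of $\log x$, by an argument that Kowalski and Soundararajan \cite{KS} showed to depend only on the Chinese remainder theorem. Such arguments say nothing about prime moduli. Welsh \cite{W2} used homogeneous dynamics to prove the equidistribution of affine lattices attached to pairs of roots of a cubic congruence, with the longer-term aim of estimates for the roots themselves that are strong enough to be sieved. We obtain such estimates here by different methods.

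\subsection{Background on roots of congruences}

\subsubsection{Quadratic setting}

Hooley \cite{Ho1} obtained a power saving for quadratic roots over all moduli by converting the Weyl sums into Kloosterman sums. Duke, Friedlander and Iwaniec \cite{DFI} and T\'oth \cite{To} then treated prime moduli. They estimate linear sums to level $x^{1/2}$, and bilinear sums whose shorter variable is at most $x^{1/3}$. The shorter variable becomes part of the modulus of an exponential sum, and this is what limits its size.

\subsubsection{Higher degree}

When a generator $\xi+t\eta$ of an ideal moves along a line, reciprocity turns $e(\vartheta_\fa/m)$ into a Kloosterman fraction in $t$. Its modulus is essentially the discriminant of the polynomial $N(\xi+t\eta)$, which for $n\geq3$ is too large for completion. Hooley \cite{Ho3} assumed a bound for the resulting short sums. Heath-Brown \cite{HB1} instead kept only the lines whose modulus factors well, and applied the $q$-analogue of van der Corput's method. This gives large prime factors of $t^3+2$, and it has been extended in \cite{Da,Br,DM,Er}. These works estimate sums over a chosen subset of the moduli, which is enough for a lower bound but not for equidistribution.

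We use Heath-Brown's treatment of a single line, with two additions. First, after summing over the ideal divisors of each element, almost every rational plane sees the mean value of the Weyl sum. A fairly sparse family of planes with friable discriminant therefore controls the sum over all ideals. Second, in a bilinear sum we move both variables at once, so that neither enters the modulus. The modulus then contains the resultant of two lines. In a Galois field this resultant is a product of complete norm forms, and we show that it is friable independently of the two discriminants. This gives bilinear estimates in every polynomial range.

\subsection{Results}

We fix an integral basis of each number field that occurs, and write $|\xi|$ for the largest absolute value of a coordinate of $\xi$. For $v=(\xi,\eta)$ and $w=(\xi',\eta')$ in $\OO^2$ we put
\[
[v,w]=\xi\eta'-\eta\xi',\qquad \BB(E,S)=\{(\xi,\eta)\in\OO^2:|\xi|\leq SE,\ |\eta|\leq E\}.
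\]
A nonzero integer is \emph{$y$-friable} if every prime power dividing it is at most $y$. An algebraic integer is $y$-friable if its norm is. We consider the following property of $K$.

\begin{itemize}
\item[(F)] For every $\epsilon>0$ there is $\epsilon'\in[0,\epsilon]$ such that, for all large $X$ and all $E\in[X^\epsilon,X]$, a proportion $\gg_\epsilon 1$ of the $v\in\BB(E,X^{\epsilon'})$ have $[v,\sigma v]$ $X^\epsilon$-friable for every $\sigma\in G\setminus\{1\}$.
\end{itemize}

\begin{theorem}\label{thm:criterion}
There is $\delta=\delta(n)>0$ such that, if the Galois field $K$ satisfies \textup{(F)}, then
\begin{equation}\label{eq:main}
\sum_{\substack{N\fp=p\leq x\\ p\nmid b}} e\Big(\frac{\bar b\,\vartheta_\fp}{p}\Big)\ll_K x^{1-\delta}
\end{equation}
for all $\vartheta\in\OO\setminus\ZZ$ and all integers $b\geq1$ with $|\vartheta|,b\leq x^\delta$. Here $\bar b$ is the inverse of $b$ modulo $p$.
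\end{theorem}

The main result is unconditional.

\begin{theorem}\label{thm:main}
If $G$ is $S_3$, or is cyclic of order $3$ or $4$, then $K$ satisfies \textup{(F)}, and so \textup{(\ref{eq:main})} holds.
\end{theorem}

\begin{corollary}\label{cor:roots}
There is an absolute $\delta>0$ with the following properties for irreducible $F\in\ZZ[X]$.
\begin{enumerate}
\item If $F$ is cubic, the points $(\mu_1/p,\mu_2/p)$, with $p\leq x$ prime and $\mu_1,\mu_2$ distinct roots of $F$ modulo $p$, have discrepancy $O_F(x^{-\delta})$ in $\RR^2/\ZZ^2$.
\item If $F$ is quartic with cyclic Galois group, the points $(\mu/p,\mu^2/p,\mu^3/p)$, with $p\leq x$ prime and $F(\mu)\equiv0\bmod p$, have discrepancy $O_F(x^{-\delta})$ in $\RR^3/\ZZ^3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $K$ be the splitting field of $F$. In (1), the roots of $F$ span a nonzero quotient, in $K/\QQ$, of a two-dimensional representation of $G$ that is irreducible over $\QQ$. Hence $1,\alpha_1,\alpha_2$ are linearly independent for any two distinct roots $\alpha_1,\alpha_2$. Apart from finitely many $p$, the pairs $(\mu_1,\mu_2)$ are the residues of $(\alpha_1,\alpha_2)$ at the ideals of norm $p$, together with those of $(\alpha_2,\alpha_1)$ if $G$ is cyclic. Apply (\ref{eq:main}) with $\vartheta/b=h_1\alpha_1+h_2\alpha_2$, followed by the Erd\H{o}s--Tur\'an--Koksma inequality. For (2), use $h_1\alpha+h_2\alpha^2+h_3\alpha^3$, where $\alpha$ is a root of $F$.
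\end{proof}

Note that only completely split primes occur in these results. We do not treat the primes modulo which a cubic has exactly one root. We also expect (F) to hold for every $K$, but are unable to prove it for cyclic quintic fields or for $G=S_4$, so the general conjecture remains open.

Implied constants may depend on $K$ and on any fixed exponents. We use without comment the divisor bound, the fact that an ideal in a field of degree $d$ has a basis with lengths $\asymp N\fa^{1/d}$, and the fact that a principal ideal has a \emph{balanced} generator, meaning one whose conjugates have comparable absolute values. A \emph{box} is a set of integer vectors given by inequalities $|x_i|\leq N_i$. The symbol $\EE$ denotes an average, and $\|\cdot\|$ without a subscript is the distance to the nearest integer.

\section{Proof of theorem \ref{thm:criterion}}

\subsection{A uniform weight on friable numbers}\label{sec:weight}

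Let $k$ be a number field of degree $d$, let $\epsilon>0$ be small and fixed, and let $Z\to\infty$. Let $\mcR$ be the set of ideals of $k$ whose norm is squarefree, lies in $[Z^{d-2\epsilon},Z^{d-\epsilon}]$, and has all its prime factors in $[Z^{\epsilon/2},Z^\epsilon]$. For $z\in\OO_k$ with $0<|z|\leq Z$ we set
\[
g(z)=\#\{\fd\in\mcR:z\in\fd\},\qquad f(z)=g(z)-\varrho,\qquad\text{where }\varrho=\sum_{\fd\in\mcR}\frac1{N\fd}.
\]
We set $g=f=0$ elsewhere. The function $g$ is bounded, since $z$ has $O(1)$ prime factors of the relevant size, and it is supported on $O(Z^{3\epsilon})$-friable numbers. By the prime ideal theorem, $\varrho\asymp1$.

The next lemma is in the spirit of \cite{FH,La,Su}. Its proof adapts the treatment of type I sums in \cite{GT2}.

\begin{lemma}\label{lem:uniform}
For every $s\geq2$,
\[
Z^{-d(s+1)}\sum_{z,h_1,\dots,h_s}\ \prod_{\iota\in\{0,1\}^s}f(z+\iota_1h_1+\dots+\iota_sh_s)=o(1).
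\]
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence of $Z$. We transfer $f$ to $\ZZ$ by $z\mapsto\sum z_i\lceil10Z\rceil^{i-1}$ and apply the inverse theorem for the Gowers norms \cite{GTZ}. It gives $|\sum f\Phi|\gg Z^d$, where $\Phi(z)=F(\mathsf g(z)\Gamma)$, $\mathsf g$ is a polynomial sequence on a fixed nilmanifold $\mathcal G/\Gamma$, and $F$ has bounded Lipschitz norm.

We use two results of \cite{GT1}, both for cubes; see also the erratum \cite{GT3}.
\begin{itemize}
\item \emph{Factorization} (theorem 10.2). Given large $M_0$ and $A_0$, there are $M\in[M_0,M_0^{O_{A_0}(1)}]$, an $M$-rational subgroup $\mathcal G'$, and a factorization $\mathsf g=\mathsf e\mathsf g'\mathsf r$. Here $\mathsf e$ is $(M,Z)$-smooth, $\mathsf r$ is $M$-rational with $\mathsf r\Gamma$ of period $q_0\leq M^{O(1)}$, and $\mathsf g'$ is totally $M^{-A_0}$-equidistributed in $\mathcal G'/(\mathcal G'\cap\Gamma)$ on the cube $|z|\leq Z$.
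\item \emph{The quantitative Leibman theorem} (theorem 8.6). Suppose that a polynomial sequence on an $M$-rational nilmanifold is not $1/M$-equidistributed on $[1,N]^d$. Then there is a nontrivial horizontal character of size $M^{O(1)}$ whose composition with the sequence has coefficients, in the binomial basis, satisfying $\|\alpha_j\|\leq M^{O(1)}N^{-|j|}$ for $j\neq0$.
\end{itemize}
In the rest of the proof the exponents $O(1)$ do not depend on $A_0$.

Let $\Phi^\sharp(z)$ be the mean of $F$ on $\mathsf e(z)\mathcal G'\mathsf r(z)\Gamma/\Gamma$. On each class modulo $q_0$ this function varies on the scale $ZM^{-O(1)}$. The ideals of $\mcR$ are coprime to $q_0$ and have bases of length $o(Z)$, so $\sum f\Phi^\sharp=o(Z^d)$.

Call $\fd\in\mcR\cup\{\OO_k\}$ \emph{exceptional} if the mean of $\Phi-\Phi^\sharp$ over $\{z\in\fd:|z|\leq Z\}$ exceeds $1/M$ in absolute value. Let $e_1,\dots,e_d$ be a reduced basis of such an ideal. Up to a negligible boundary, we tile the set by progressions
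\[
z_0+q_0\Big\{\sum n_ie_i:1\leq n_i\leq N\Big\}
\]
of diameter $ZM^{-O(1)}$. On one of them $\mathsf g'$ fails to be $M^{-O(1)}$-equidistributed modulo $\mathcal G'\cap\mathsf r(z_0)\Gamma\mathsf r(z_0)^{-1}$, so the Leibman theorem provides a character $\chi$.

We multiply $\chi$ by an integer of size $M^{O(1)}$ to make it a character for $\mathcal G'\cap\Gamma$, and to clear the denominators that come from $q_0$ and from the binomial coefficients. On all of $\fd$, the polynomial $\phi=\chi\circ\mathsf g'$ is then a polynomial with integer values plus a real polynomial whose gradient is at most $M^{O(1)}/Z$ on the cube. Thus
\begin{equation}\label{eq:nearzero}
\|\phi(z)-\phi(0)\|\leq M^{O(1)}|z|/Z\qquad(z\in\fd,\ |z|\leq Z).
\end{equation}

Suppose that $\OO_k$ is exceptional, or that the exceptional ideals of $\mcR$ have $\sum1/N\fd>1/M$. By the pigeonhole principle, a single $\chi$ serves for a set of ideals with $\sum1/N\fd\geq M^{-O(1)}$. Since $g$ is bounded, for each fixed $\lambda>0$ and all large $Z$ these ideals cover a proportion $M^{-O(1)}$ of the cube $|z|\leq\lambda Z$. This proportion does not depend on $\lambda$.

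Take $\lambda$ to be a sufficiently large fixed power of $1/M$. Then (\ref{eq:nearzero}) and the Erd\H{o}s--Tur\'an inequality show that $e(h\phi)$ has mean at least $M^{-O(1)}$ in absolute value on this cube, for some $1\leq h\leq M^{O(1)}$. If $A_0$ is large, this contradicts the total equidistribution of $\mathsf g'$.

We conclude that $|\sum f\Phi|\ll Z^d/M_0$. As $M_0$ is arbitrary, this is a contradiction.
\end{proof}

\subsection{Concatenation}

The following lemma lets us replace $g$ by $\varrho$ inside a multilinear average. It is a concatenation result in the sense of Tao and Ziegler \cite{TZ}. The iterated Cauchy--Schwarz argument is that of Kuca \cite{Ku} and Kravitz, Kuca and Leng \cite{KKL}, and we include it for completeness. Green and Sawhney \cite{GS} have combined concatenation with the inverse theorem in a different bilinear problem.

\begin{lemma}\label{lem:concat}
Let $f$ be as above, and identify $\OO_k$ with $\ZZ^d$. Let $\omega$, $t$ and $x$ range over boxes of fixed dimensions, the last of which is $\mathcal X$, with all sides at least $Z^c$ for a fixed $c>0$. For each $\omega$, let $\ell_\omega$ be a linear map into $\ZZ^d$, and let $F_{1,\omega},\dots,F_{s,\omega}$ be bounded functions of $x$, where $s\geq1$. Assume the following.
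\begin{enumerate}
\item For each $\gamma>0$ there is $C$ such that, outside a proportion $\gamma$ of the $\omega$, the map $\ell_\omega$ takes no value on more than $CZ^{-d}|\mathcal X|$ points of $\mathcal X$.
\item The function $F_{j,\omega}$ is invariant under translation by vectors $h_j(t,\omega)$ that are linear in $t$ and lie in a bounded dilate of $\mathcal X$.
\item The map $D_j(t,\omega)=\ell_\omega(h_j(t,\omega))$ is a fixed polynomial map with integer coefficients. Its values span $\QQ^d$, and each of its monomials has maximum $\asymp Z$.
\end{enumerate}
Then $\EE_\omega\big|\EE_x f(\ell_\omega x)\prod_jF_{j,\omega}(x)\big|=o(1)$.
\end{lemma}

\begin{proof}
For probability measures $\mu_1,\dots,\mu_s$ supported on $|h|\ll Z$, define the box norm by
\[
\|f\|_{\mu_1,\dots,\mu_s}^{2^s}=Z^{-d}\sum_z\EE\prod_{\iota\in\{0,1\}^s}f(z+h_1^{\iota_1}+\dots+h_s^{\iota_s}),
\]
where the $h_j^0,h_j^1$ are independent with law $\mu_j$.

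Fix $\gamma>0$ and shrink the box for $t$ by the factor $\gamma$. Let $\mu_{j,\omega}$ be the resulting law of $D_j(t,\omega)$. Replacing $x$ by $x+\sum_jh_j(t_j,\omega)$ changes the average by $O(\gamma)$, and afterwards $F_{j,\omega}$ does not depend on $t_j$. We apply the Cauchy--Schwarz inequality $s$ times and use (1). This bounds the average by
\[
O(\gamma)+O_\gamma\big(\EE_\omega\|f\|_{\mu_{1,\omega},\dots,\mu_{s,\omega}}\big).
\]
Suppose that the last average is $\gg1$ along a sequence of $Z$.

We claim that, for any bounded real function $f$ supported on $|z|\ll Z$, any lists of measures $\vec\mu_\omega$, and any measures $\nu_\omega$,
\begin{equation}\label{eq:double}
\EE_\omega\|f\|_{\vec\mu_\omega,\nu_\omega}\geq\delta
\quad\Longrightarrow\quad
\EE_{\omega,\omega'}\|f\|_{\vec\mu_\omega,\vec\mu_{\omega'},\nu_\omega*\nu_{\omega'}}\gg\delta^{O(1)}.
\end{equation}
Indeed, the defining power of the first norm is $\langle f,\mathcal D_\omega\rangle$, where the dual function $\mathcal D_\omega$ collects the vertices $\iota\neq0$. By Cauchy--Schwarz, $\EE\langle\mathcal D_\omega,\mathcal D_{\omega'}\rangle\gg\delta^{O(1)}$. In this inner product, fix the differences $h$ and $h'$ that come from $\nu_\omega$ and $\nu_{\omega'}$. What remains is a Gowers inner product for the list $(\vec\mu_\omega,\vec\mu_{\omega'})$, with $f(z+h)f(z+h')$ at the vertex $0$ and bounded functions at the other vertices. It is therefore
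\[
\ll\|f(\cdot+h)f(\cdot+h')\|_{\vec\mu_\omega,\vec\mu_{\omega'}}.
\]
Since $h-h'$ is distributed as the difference of two samples from $\nu_\omega*\nu_{\omega'}$, H\"older's inequality gives (\ref{eq:double}). If $\vec\mu_\omega$ is empty, the inner product is simply $\|f\|^2_{\nu_\omega*\nu_{\omega'}}$.

Any measures that do not depend on $\omega$ may be carried through (\ref{eq:double}) unchanged, by first absorbing the corresponding differences into $f$. We now iterate, always with respect to a single one of the indices introduced so far. An index carrying $m$ unconvolved measures is replaced by two indices carrying $m-1$ each. Hence after $O(1)$ steps every measure is a convolution of two independent copies of some $\mu_{j,\omega}$. We treat the whole tuple of indices as one index and repeat. For any fixed power of two $m$, we arrive at
\[
\EE\|f\|_{\nu_1,\dots,\nu_J}\gg1,
\]
where each $\nu_i$ is a convolution of $m$ independent copies of some $\mu_{j,\omega}$. We may assume $J\geq2$, since adding a direction does not decrease a box norm by more than a constant factor.

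For such a measure,
\[
\EE\sum_h\nu_i(h)^2=\int_{\RR^d/\ZZ^d}\big(\EE_\omega|\hat\mu_{j,\omega}(\alpha)|^2\big)^m\,d\alpha.
\]
The quantity in parentheses is the mean of $e(\alpha\cdot D_j(t-t',\omega))$. We use Weyl's inequality in several variables: if a polynomial phase has mean at least $\delta$ on a box whose sides exceed $\delta^{-O(1)}$, then for some $q\ll\delta^{-O(1)}$, each nonconstant coefficient multiplied by $q$ lies within $\delta^{-O(1)}/(\text{maximum of its monomial})$ of an integer. This is the abelian case of \cite[Theorem 8.6]{GT1}, \cite{GT3}.

By (3), if $\delta\geq Z^{-c'}$ for a small $c'>0$, the set of $\alpha$ on which the mean exceeds $\delta$ has measure $\ll\delta^{-O(1)}Z^{-d}$. The integral is therefore $\ll Z^{-d}$ once $m$ is large.

By Markov's inequality, some choice of the indices has both $\|f\|_{\nu_1,\dots,\nu_J}\gg1$ and $\sum_h\nu_i(h)^2\ll Z^{-d}$ for all $i$. The law of $h_i^1-h_i^0$ is then pointwise $O(Z^{-d})$. By positivity we may replace these laws, one at a time, by $Z^{-d}$ times counting measure. This contradicts lemma \ref{lem:uniform}.
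\end{proof}

\subsection{Several planes at once}

Let $A=K^r$ and $d=rn$. For $v=(v_1,\dots,v_r)=(\xi,\eta)\in\OO_A^2$ we define
\begin{equation}\label{eq:Delta}
\Delta(v)=\prod_{a\neq a'}(\xi_a\eta_{a'}-\xi_{a'}\eta_a)=\pm\prod_{(i,1)\neq(j,\sigma)}N[v_i,\sigma v_j].
\end{equation}
Here $a,a'$ run over the $d$ homomorphisms $A\to\mathbb C$. The second product is over $1\leq i,j\leq r$ and $\sigma\in G$, omitting the terms with $i=j$ and $\sigma=1$.

\begin{proposition}\label{prop:planes}
Assume \textup{(F)}, and fix $r$ and $c,\epsilon>0$. If $X$ is large and $X^c\leq E_i\leq X$, then $\Delta(v)$ is $X^\epsilon$-friable for a proportion at least $X^{-\epsilon}$ of the $v\in\prod_i\BB(E_i,1)$.
\end{proposition}

\begin{proof}
Let $\epsilon_0$ be small in terms of $\epsilon,c,r,n$, and let $S=X^{\epsilon'}$ be given by (F) for $\epsilon_0$. We decrease each $E_i$ by a factor between $X^{\epsilon_0}$ and $X^{O(\epsilon_0)}$, so that any two of them differ by a factor of at least $X^{\epsilon_0}$. It now suffices to find a positive proportion of $v\in\prod\BB(E_i,S)$ for which every factor in (\ref{eq:Delta}) is $X^{O(\epsilon_0)}$-friable.

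Suppose that $E_1\geq X^{\epsilon_0}E_2$. Take the weight $g$ for the field $K$, with exponent $\epsilon_0$ and with $Z$ a large constant times $SE_1E_2$. We claim that, uniformly for bounded functions $\alpha$ and $\beta$,
\begin{equation}\label{eq:cut}
\EE_{v\in\BB(E_1,S)}\,\EE_{w\in\BB(E_2,S)}\ \alpha(v)\beta(w)\Big(\prod_{\sigma\in G}g([v,\sigma w])-\varrho^n\Big)=o(1).
\end{equation}
The values $[v,\sigma w]=0$ are negligible. By telescoping, it is enough to treat a product in which one factor is $f([v,\sigma_0w])$ and the others are bounded functions of the remaining $[v,\sigma w]$. The Cauchy--Schwarz inequality in $v$ removes $\alpha$ and introduces a second copy $w'$ of $w$.

We apply lemma \ref{lem:concat} with $\omega=(w,w')$, $x=v$ and $\ell_\omega(v)=[v,\sigma_0w]$. Every other factor is a function of $[v,w_j]$, where $w_j$ is either $\sigma w$ with $\sigma\neq\sigma_0$, or $\sigma w'$. It is invariant under $h_j=tw_j$, for $t\in\OO$ with $|t|\leq E_1/E_2$. The polynomial $D_j=t[w_j,\sigma_0w]$ is nonzero, so its values span $K$, and its monomials have size $SE_1E_2$. This verifies (2) and (3).

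For (1), write $\sigma_0w=(\xi',\eta')$ and $\fg=\xi'\OO+\eta'\OO$. Outside a small proportion of the $w$, we have $N\fg\ll1$ and $|N\eta'|\gg E_2^n$. Two points with the same image differ by $t\sigma_0w$, where $t\eta'\in\eta'\fg^{-1}$ and $|t\eta'|\leq2E_1$. Each fibre thus has $\ll(E_1/E_2)^n\asymp Z^{-n}|\BB(E_1,S)|$ points. This proves (\ref{eq:cut}).

Now average, over $\prod\BB(E_i,S)$, the product of the following weights: for each $i$, the indicator that $v_i$ is as in (F), and for each unordered pair $\{i,j\}$, the weight $\prod_\sigma g([v_i,\sigma v_j])$ at the appropriate scale. When the other variables are fixed, (\ref{eq:cut}) replaces the weight of one pair by a positive constant. Doing this for each pair in turn shows that the average is $\gg1$. The weights are bounded, so the proposition follows.
\end{proof}

\subsection{Sampling by planes}

In the next lemma $\hat f(\alpha)=\sum f(\xi)e(-\alpha\cdot\xi)$, and $f$ is no longer the function of section \ref{sec:weight}.

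\begin{lemma}\label{lem:sampling}
Let $1\leq Q\leq T$ and $E_1,\dots,E_d\geq T^4$, and put $X_i=TE_i$ and $V=\prod X_i$. Let $f:\ZZ^d\to\mathbb C$ be bounded and supported on $|\xi_i|\ll X_i$. Suppose that $\hat f\ll VQ^{-d-1}$ on
\[
\mathfrak M=\bigcup_{q\leq Q}\ \bigcup_{a\in\ZZ^d}\{\alpha:|\alpha_i-a_i/q|\leq Q/X_i\text{ for all }i\}.
\]
Then
\[
\sum_{|\xi_i|,|\eta_i|\leq E_i}\ \sum_{|u|\leq T}\Big|\sum_{|t|\leq T}f(u\xi+t\eta)\Big|\ll T^{2+o(1)}Q^{-1/(d+2)}\prod_i E_i^2.
\]
\end{lemma}

\begin{proof}
Put $Y=Q^{1/(d+2)}$. We discard $(u,t)=(0,0)$ and the pairs with $\max(|u|,|t|)<\gcd(u,t)T/Y$. There are $O(T^2/Y)$ of these, so their contribution is acceptable.

Let $\Sigma$ be the sum of the squares of the remaining inner sums. We majorize the ranges of $\xi$ and $\eta$ by weights whose Fourier transforms are supported in $|\alpha_i|\leq1/E_i$. This gives
\[
\Sigma\ll\prod_iE_i^2\sum_{u,t,t'}\iint|\hat f(\alpha)|\,|\hat f(\alpha')|\,d\alpha\,d\alpha',
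\]
where the integral is restricted by
\[
\|u(\alpha_i-\alpha_i')\|\leq1/E_i,\qquad\|t\alpha_i-t'\alpha_i'\|\leq1/E_i.
\]
By symmetry we may replace the integrand by $|\hat f(\alpha)|^2$.

For fixed $\alpha$, the difference $\beta$ of two admissible $\alpha'$ satisfies $\|u\beta_i\|,\|t'\beta_i\|\leq2/E_i$. Since $E_i>4T$, this places $\beta_i$ within $2/(E_i\max(|u|,|t'|))$ of a multiple of $1/\gcd(u,t')$. The admissible $\alpha'$ therefore have measure $\ll Y^d/V$.

The restrictions also imply that $\|u(t-t')\alpha_i\|\leq2T/E_i$. There are $O(T^2)$ triples with $t=t'$. Each value of $D=|u(t-t')|\in[1,2T^2]$ comes from at most $T^{1+o(1)}$ triples. Since $E_i>8T^3$, all $D$ with $\|D\alpha_i\|\leq2T/E_i$ for every $i$ give the same rational approximation $a/q$ to $\alpha$, which we take in lowest terms. They satisfy
\[
q\mid D,\qquad D|\alpha_i-a_i/q|\leq2T^2/X_i.
\]
If $\alpha\notin\mathfrak M$, there are consequently at most $2T^2/Q$ of them.

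Finally, $\int|\hat f|^2\ll V$. Also $\int_{\mathfrak M}|\hat f|^2\ll V/Q$, because $\mathfrak M$ has measure $\ll Q^{2d+1}/V$. Hence $\Sigma\ll T^{3+o(1)}Y^dQ^{-1}\prod E_i^2$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

We will apply this lemma to a function minus a truncation of its Fourier expansion, and we need a bound for the truncation. Let $A$ be a product of number fields. The conductor $\fd_\chi$ of an additive character $\chi$ of $\OO_A$ of finite order is the largest ideal in its kernel.

\begin{lemma}\label{lem:ramanujan}
Let $D\geq1$ be fixed. Suppose that $\gamma(\chi)\ll1/N\fd_\chi$, and that $\gamma(\chi(u\,\cdot))=\gamma(\chi)$ whenever $u\equiv1\bmod D$ is coprime to $\fd_\chi$. Then for $b\in\OO_A$ with $Nb\neq0$, and any $\epsilon>0$,
\[
\sum_{\ord\chi\leq Q}\gamma(\chi)\chi(b)\ll(Q|Nb|)^\epsilon.
\]
\end{lemma}

\begin{proof}
Consider the characters of a given conductor $\fd$. There are at most $N\fd$ of them, and they all have the same order. We may replace $\chi(b)$ by the mean of $\chi(ub)$ over the $u$ in the statement.

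The character $\chi(b\,\cdot)$ has conductor $\fc=\fd/(\fd+b\OO_A)$, and the mean factors over primes. At a prime not dividing $D$ it is a normalized Ramanujan sum. At a prime dividing $D$ it vanishes unless the exponent of that prime in $\fc$ is bounded. The mean is therefore $\ll N\fc^{-1+\epsilon}$. Now sum over $\fc$, which has norm $Q^{O(1)}$, and over the ideal divisors of $b$.
\end{proof}

\subsection{Short sums to friable moduli}

We need the following form of the $q$-van der Corput method, compare \cite[Theorem 2]{HB1}.

\begin{lemma}\label{lem:vdc}
Let $p$ be a prime and $j\geq1$. Let $f_1,f_2\in\ZZ[t]$ have $\deg f_1<\deg f_2=d$, and suppose that $f_1\not\equiv0\bmod p^j$ and that $p$ does not divide the leading coefficient of $f_2$. Let $g_1,\dots,g_k$ be functions bounded by $1$, with periods $r_i$ coprime to $p$. If $p^j$ and all the $r_i$ are at most $T^{1/4}$, then for any interval $I$ of length $O(T)$,
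\[
\sum_{t\in I,\ p\nmid f_2(t)}g_1(t)\cdots g_k(t)\,e\Big(\frac{f_1(t)\overline{f_2(t)}}{p^j}\Big)\ll_{d,k}Tp^{-2^{-k-2}}.
\]
\end{lemma}

\begin{proof}
We may assume that $p$ is large and that $f_1\not\equiv0\bmod p$. Let $g$ have period $r\leq T^{1/4}$, and let $g$ and $H$ be bounded. Averaging over the shifts by $hr$ with $0\leq h<p$, and applying Cauchy--Schwarz, gives
\[
\Big|\frac1T\sum_{t\in I}g(t)H(t)\Big|^2\ll\frac1p+\max_{0<h<p}\Big|\frac1T\sum_{t\in I_h}H(t+hr)\overline{H(t)}\Big|
\]
for suitable intervals $I_h$. If $j\geq2$, we first use this with $g=1$ and $r=p^{j-1}$. This replaces the modulus by $p$ and the function $f_1/f_2$ by $h(f_1/f_2)'$. We then use it with $r=r_1,\dots,r_k$ to remove the $g_i$.

At every stage the phase is a nonzero rational function modulo $p$ that has bounded degree and vanishes at infinity. Indeed, differentiation preserves a pole of order less than $p$, and a nonempty set of fewer than $p$ poles is not invariant under a nonzero translation. By Weil's bound, the last sum is $\ll Tp^{-1/2}+p$.
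\end{proof}

\subsection{Sums over cyclic ideals}

An ideal $\fa=(\fa_1,\dots,\fa_r)$ of $\OO^r$ is cyclic exactly when the $\fa_i$ are cyclic and their norms $m_i$ are pairwise coprime. For $I\subset\{1,\dots,r\}$ we write $\fa_I=\prod_{i\in I}\fa_i$ and $m_I=\prod_{i\in I}m_i$.

\begin{proposition}\label{prop:cyclic}
Assume \textup{(F)}. Fix $r$, $c>0$, and a nonempty family $\mathcal I$ of nonempty subsets of $\{1,\dots,r\}$, all of the same size. There is $\delta=\delta(n,r,c)>0$ with the following property. Let $x^c\leq x_i\leq x$ and $x_i'\leq2x_i$. Let $\vartheta\in\OO\setminus\ZZ$, $b\geq1$ and the integers $h_I\neq0$ all have size at most $x^\delta$, and let the $c_i$ be coprime to $b$. Then
\[
\sum_{\substack{\fa\ \mathrm{cyclic}\\ x_i<m_i\leq x_i',\ m_i\equiv c_i\bmod b}}\ \prod_{I\in\mathcal I}e\Big(\frac{h_I\bar b\,\vartheta_{\fa_I}}{m_I}\Big)\ll x_1\cdots x_r\,x^{-\delta}.
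\]
\end{proposition}

\begin{proof}
Let $\psi(\fa)$ be the summand, extended by zero, and put $M=\sum\psi(\fa)/N\fa$. By partial summation it suffices to bound $M$ by a negative power of $x$. Let $A=K^r$ and $d=rn$, and set
\[
T=x^{c/10n},\qquad Z=T^{\epsilon_1},\qquad Q=T^{\epsilon_2},\qquad y=T^{\epsilon_3}.
\]
Here $\epsilon_1$ is small in terms of $n,r,c$, then $\epsilon_2$ is small in terms of $\epsilon_1$, and then $\epsilon_3$ is small in terms of $\epsilon_2$. We take $\delta$ so small that $x^\delta\leq Z$. We also set
\[
X_i=Q^{5r}x_i^{1/n},\qquad E_i=X_i/T,\qquad U=Q^{d+3}.
\]

\emph{Choice of planes.} For $v=(\xi,\eta)\in\OO_A^2$, consider the rational polynomial of degree less than $n|I|$ that takes the value $\vartheta$ at $\xi_i/\eta_i$ for each $i\in I$. Let $C_I(v)$ be its coefficient in degree $n|I|-1$, divided by $\prod_{i\in I}N\eta_i$.

This coefficient is a divided difference of the conjugates of $\vartheta$. These are not all equal, so $C_I$ has a pole and is a nonzero rational function of $v$. It is homogeneous of degree $-n$ in $v_i$ for $i\in I$, and it does not depend on the other $v_i$. The $C_I$ are therefore linearly independent. In particular, for nonzero integers $l_1,\dots,l_r$ and $l_I=\prod_{i\in I}l_i$, the function
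\[
C_l(v)=\sum_{I\in\mathcal I}h_Il_IC_I(v)
\]
does not vanish identically.

There is a set $\mathcal P$, comprising a proportion at least $1/y$ of $\prod\BB(E_i,1)$, on which the following hold.
\begin{enumerate}
\item[(a)] $\Delta(v)$ is $y$-friable.
\item[(b)] $\xi\OO_A+\eta\OO_A$ is a fixed ideal $\fg$ with $N\fg\leq y$.
\item[(c)] $|\xi_a\eta_{a'}-\xi_{a'}\eta_a|\geq E_aE_{a'}/T$ for $a\neq a'$, where $E_a=E_i$ if $a$ belongs to the $i$th factor.
\item[(d)] $C_l(v)\neq0$ whenever $0<|l_i|\leq Z$ for all $i$.
\end{enumerate}
Indeed, proposition \ref{prop:planes} gives (a) for a proportion $y^{-1/10}$. Condition (c) fails for a proportion $O(T^{-1/2})$, since it concerns small values of a fixed quadratic form. Condition (d) fails for a proportion $O(Z^rT^{-4})$. The ideal in (b) has norm greater than $y^{1/2}$ for a proportion at most $y^{-1/2+o(1)}$, and we then choose $\fg$ by the pigeonhole principle.

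Let $J=40d^2$ and $P=(T/U)^{1/J}$. For $v\in\mathcal P$, let $\mathcal U(v)$ be the set of products of $J$ distinct primes in $(P/2,P]$ that divide neither $N\eta$ nor the numerator of any $C_l(v)$ in (d). Only $O(Z^r)$ primes are excluded, so $|\mathcal U(v)|\geq T^{1-o(1)}/U$. We define
\[
D(\alpha)=\sum_{\fa:\ \alpha\in\fg\fa}\psi(\fa)\qquad(\alpha\in\OO_A).
\]

\emph{Cancellation on a line.} Let $v\in\mathcal P$ and $u=u_0u_1$, with $1\leq u_0\leq U$ and $u_1\in\mathcal U(v)$. Put $\xi_t=u\xi+t\eta$. We claim that
\begin{equation}\label{eq:line}
\sum_{|t|\leq T}D(\xi_t)\ll T/Z.
\end{equation}

The integer $q=|\Delta(u\xi,\eta)|=u^{d(d-1)}|\Delta(v)|$ is $T^{1/10}$-friable, and $q\leq T^{O(1)}$. The lattice spanned by the $(u\xi)^j\eta^{d-1-j}$, $0\leq j<d$, has discriminant $\pm q$, so it contains $q\OO_A$. It follows that if $\fb$ contains $\xi_t$ and has norm coprime to $q$, then $\OO_A/\fb$ is generated additively by $\eta^{d-1}$. Thus $\fb$ is cyclic and $\eta$ is a unit modulo $\fb$.

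The same argument for $K^I$ gives $P_I\in\ZZ[t]$, of degree less than $n|I|$, with $P_I(u\xi_i/\eta_i)=q\vartheta$ for $i\in I$. Hence
\begin{equation}\label{eq:root}
q\,\vartheta_{\fb_I}\equiv P_I(-t)\pmod{N\fb_I}.
\end{equation}
Lagrange interpolation and (c) give $P_I(-t)/q\ll ZT^{2n|I|}$.

A term of $D(\xi_t)$ corresponds to a factorization $(\xi_t)=\fl\fa$ with $\fg\mid\fl$ and $N\fl\ll Q^{5rd}$. There are fewer than $Z$ such $\fl$, and we fix one. Write $\fa=\fa'\fa''$, where $m'=N\fa'$ is composed of primes dividing $q$, and $N\fa''$ is coprime to $q$.

If $m'>Z^4$, then $\xi_t$ lies in a cyclic ideal $\fc$ with $Z^4<N\fc\leq Z^4T^{1/10}$, whose norm is composed of primes dividing $q$. There are $T^{o(1)}$ such ideals. Since $u\xi\OO_A+\eta\OO_A$ contains $u_0\fg$, it has norm at most $Z$. The $t$ with $\xi_t\in\fc$ therefore lie in a progression of modulus at least $Z^3$. These terms contribute at most $T^{1+o(1)}Z^{-3}$ for each $\fl$, which is acceptable.

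Now fix $\fa'$ as well, with $m'\leq Z^4$. We split the range of $t$ into $O(1)$ intervals, on each of which the signs of the norms $N\xi_{t,i}$ and the conditions $x_i<m_i\leq x_i'$ are constant. Then $m_i=N\xi_{t,i}/l_i$ with $l_i=\pm N\fl_i$. By (\ref{eq:root}), the Chinese remainder theorem and reciprocity,
\[
e\Big(\frac{h_I\bar b\,\vartheta_{\fa_I}}{m_I}\Big)
=e\Big(\frac{h_I\overline{bm_I''}\,\vartheta_{\fa_I'}}{m_I'}\Big)\,
e\Big(-\frac{h_I\overline{m_I''}\,P_I(-t)}{bm_I'q}\Big)\,
e\Big(\frac{h_IP_I(-t)}{bqm_I}\Big).
\]
The last factor is $1+O(1/T)$, since $m_I\geq T^{10n|I|}$.

The remaining conditions on $t$ are that $\xi_t\in\fl\fa'$, that the $m_i''$ are coprime to $q$, and that $m_i\equiv c_i\bmod b$. Their indicator function, multiplied by the first two factors above for each $I$, is a product over the prime powers $\ell^j\,\|\,R$ of functions of $t\bmod\ell^j$ bounded by $1$. Here $R=N(\fl\fa')\,bm'q$. These prime powers are at most $T^{1/8}$, and $R\leq T^{O(1)}$.

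Choose a prime $p\mid u_1$, and let $p^j\,\|\,q$. As $p>Z^{10}$, it does not divide $N(\fl\fa')b$. The factor at $p$ is $e(af_1(t)\overline{f_2(t)}/p^j)$, supported on $p\nmid f_2(t)$. Here $p\nmid a$, $f_2(t)=N\xi_t$, and $f_1\in\ZZ[t]$ is defined by
\[
\frac{f_1(t)}{qf_2(t)}=\sum_{I\in\mathcal I}\frac{h_Il_IP_I(-t)}{q\prod_{i\in I}N\xi_{t,i}}
=\pm\frac{u^{1-n|I|}C_l(v)}{t}+O(t^{-2})\qquad(t\to\infty).
\]
By the choice of $u_1$, the coefficient of $1/t$ is not $p$-integral, whereas the leading coefficient $N\eta$ of $f_2$ is coprime to $p$. Hence $f_1\not\equiv0\bmod p^j$.

We group the other prime powers dividing $R$ into $O(1)$ moduli, each at most $T^{1/4}$, and apply lemma \ref{lem:vdc}. The sum over $t$ is $O(T^{1-\kappa})$, where $\kappa>0$ depends only on $n,r,c$. Summing over the at most $Z^{5+o(1)}$ choices of $\fl$ and $\fa'$ proves (\ref{eq:line}), provided that $\epsilon_1\leq\kappa/7$.

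\emph{Comparison with the mean.} By orthogonality, $D=\sum_\chi\gamma(\chi)\chi$, where
\[
\gamma(\chi)=\sum_{\fa:\ \fg\fa\subset\fd_\chi}\frac{\psi(\fa)}{N(\fg\fa)}\ll\frac1{N\fd_\chi}.
\]
Let $D^\sharp$ be the part of this sum with $\ord\chi\leq Q$. Let $w$ be a smooth cutoff at the scales $X_i$ that equals $1$ when $|\alpha_i|\leq2X_i$ for all $i$. Let $f=w\,(D-D^\sharp)$ where $N\alpha\neq0$, and $f=0$ elsewhere. By lemma \ref{lem:ramanujan}, $f\ll T^{o(1)}$.

We verify the hypothesis of lemma \ref{lem:sampling}, where $V=\prod X_i^n$. The points with $N\alpha=0$ contribute $O(VQ^{-5d})$ to the Fourier transform of $w(D-D^\sharp)$, so we may restore them. Now apply Poisson summation to the terms belonging to one ideal $\fa$. A character of $\OO_A/\fg\fa$ of order greater than $Q$, and a rational point with denominator $q_0\leq Q$, are distinct points of the dual lattice of $q_0\fg\fa$. After scaling the $i$th factor by $X_i$, the points of this dual lattice are $\gg Q^3$ apart. So on $\mathfrak M$ these terms are smaller than $V$ by any power of $Q$.

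We apply lemma \ref{lem:sampling} to $T^{-o(1)}f$, and keep only the terms with $v\in\mathcal P$ and $u=u_0u_1$ as above. These products $u_0u_1$ are distinct, as $U<P/2$. We obtain $v\in\mathcal P$ and $u_1\in\mathcal U(v)$ with
\[
\EE_{1\leq u_0\leq U}\,\EE_{|t|\leq T}\,(D-D^\sharp)(u_0u_1\xi+t\eta)\ll yT^{o(1)}Q^{-1/(d+2)}.
\]
By (\ref{eq:line}), the mean of $D$ here is $O(1/Z)$.

There are $O(Q^{d+1})$ characters in $D^\sharp$, and their orders are coprime to $u_1$. Each has mean $1$ if $\chi(\xi)=\chi(\eta)=1$, and mean $O(Q/U)$ otherwise. For cyclic $\fa$ we have $\OO_A=\ZZ+\fa$, and hence
\[
\ZZ\xi+\ZZ\eta+\fg\fa=\fg.
\]
So exactly $N\fg$ characters of $\OO_A/\fg\fa$ are trivial on $\xi$ and $\eta$, and all of them have order at most $y\leq Q$. The mean of $D^\sharp$ is therefore $M+O(1/Q)$. We conclude that $M\ll Q^{-1/(d+3)}$.
\end{proof}

\subsection{Sums over primes}

We can now prove theorem \ref{thm:criterion}. For an ideal $\fa\subset\OO$, let $\psi(\fa)=e(\bar b\vartheta_\fa/N\fa)$ if $\fa$ is cyclic with norm coprime to $b$, and let $\psi(\fa)=0$ otherwise. It suffices to save a power of $x$ in $\sum_{N\fa\leq x}\Lambda(\fa)\psi(\fa)$. We will use the identity
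\begin{equation}\label{eq:crt}
\psi(\fd\fa)=e\Big(\frac{\overline{bm}\,\vartheta_\fd}{N\fd}\Big)\,e\Big(\frac{\overline{bN\fd}\,\vartheta_\fa}{m}\Big),\qquad m=N\fa,
\end{equation}
valid when $\fd$ and $\fa$ are cyclic and $N\fd$, $m$, $b$ are pairwise coprime. Its first factor depends on $\fa$ only through $m\bmod N\fd$.

Let $\delta_1$ be the exponent in proposition \ref{prop:cyclic} for $r=1$ and $c=1/2$. We apply Vaughan's identity for ideals, see \cite[Section 13.4]{IK}, with both parameters equal to $V=x^{\delta_1/100}$. We take $\delta$ so small that $b,|\vartheta|\leq V$.

After partial summation, the linear terms are sums of $\psi(\fd\fa)$ with $N\fd\leq V^2$ and $N\fa$ in an interval. Write $\fa=\fa_0\fa_1$, where $\fa_0$ is the part of $\fa$ above the primes dividing $N\fd$. The terms with $N\fa_0>V^3$ contribute at most $x^{1+o(1)}V^{-3}$ in total. For the other terms we use (\ref{eq:crt}), and split $N\fa_1$ into dyadic intervals and into classes modulo $bN(\fd\fa_0)\leq V^6$. Intervals below $x^{1/2}$ are estimated trivially. For the rest, proposition \ref{prop:cyclic} gives a total of $O(V^{11}x^{1-\delta_1+o(1)})$.

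The bilinear terms have the form $\sum\alpha(\fa)\Lambda(\fb)\psi(\fa\fb)$, where $N\fa,N\fb>V$, $N(\fa\fb)\leq x$ and $\alpha\ll x^{o(1)}$. Since $\fb$ is a prime power, we may impose that $N\fa$ and $N\fb$ are coprime, at a cost of $x^{1+o(1)}V^{-1/2}$. We remove the condition $N(\fa\fb)\leq x$ by Perron's formula, and restrict to dyadic ranges $N\fa\sim x_1$ and $N\fb\sim x_3$.

By two applications of Cauchy--Schwarz, the fourth power of the resulting sum is at most $x^{o(1)}(x_1x_3)^2$ times
\begin{equation}\label{eq:box}
\sum_{\substack{m_1,m_2\sim x_1,\ m_3,m_4\sim x_3\\ (m_1m_2,\,m_3m_4)=1}}\psi(\fa_1\fa_3)\overline{\psi(\fa_1\fa_4)}\,\overline{\psi(\fa_2\fa_3)}\psi(\fa_2\fa_4),
\end{equation}
where the sum is over ideals $\fa_i$ with norms $m_i$.

Write $\fa_i=\fd_i\fa_i'$, where $\fd_i$ is the part above the primes dividing $\gcd(m_1,m_2)\gcd(m_3,m_4)$. The integer $D=\prod N\fd_i$ is squarefull, so the terms with $D>x^{\delta_2}$ contribute at most $(x_1x_3)^2x^{-\delta_2/2+o(1)}$.

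For fixed $\fd_i$, the tuple $(\fa_i')$ runs over the cyclic ideals of $\OO^4$ whose norms are coprime to $bD$ and lie in given intervals. We fix these norms modulo $bD$ and use (\ref{eq:crt}). This produces the sum in proposition \ref{prop:cyclic}, with modulus $bD$ and
\[
\mathcal I=\{\{1,3\},\{1,4\},\{2,3\},\{2,4\}\},\qquad h_I=\pm D\Big/\prod_{i\in I}N\fd_i,\qquad c=\delta_1/200.
\]
If $\delta_2$ and $\delta$ are small compared with the exponent in that proposition, then (\ref{eq:box}) is $\ll(x_1x_3)^2x^{-\delta_2/3}$. The bilinear terms therefore also save a power of $x$, and theorem \ref{thm:criterion} follows. \qed

\section{Proof of theorem \ref{thm:main}}

It remains to verify (F). As $\epsilon$ is arbitrary, it is enough to obtain $X^{O(\epsilon)}$-friable values, where the constant in the exponent is absolute.

\subsection{Cyclic cubic extensions}

Suppose that $\sigma\in G$ has order $3$, and let $k$ be its fixed field, of degree $m=n/3$. The map $z(v)=\sigma[v,\sigma v]$ is $k$-bilinear and alternating in the two entries of $v$. For $\lambda\in K$ it satisfies
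\begin{equation}\label{eq:scale}
z(\lambda v)=\lambda'z(v),\qquad\text{where }\lambda'=\sigma(\lambda)\sigma^2(\lambda).
\end{equation}
Since $[v,\sigma^2v]=-\sigma^2[v,\sigma v]$, the next lemma proves (F) when $G$ has order $3$.

\begin{lemma}\label{lem:cubic}
Let $\epsilon>0$ and $y=X^{70n\epsilon}$. If $X$ is large, $1\leq S\leq X^\epsilon$ and $X^\epsilon\leq E\leq X$, then $z(v)$ is $y$-friable for a proportion $\gg_\epsilon1$ of the $v\in\BB(E,S)$.
\end{lemma}

\begin{proof}
If $E\leq X^{30\epsilon}$, every nonzero value of $z$ is $y$-friable. We argue by induction, increasing the upper limit for $E$ by the factor $X^{\epsilon/2}$ at each of $O(1/\epsilon)$ steps. Each step multiplies $z(v)$ by one new prime.

Let $P\in[X^{2\epsilon},X^{3\epsilon}]$ be a power of two. With a small constant $c>0$, put
\[
E_0=c^2E(S/P)^{1/2},\qquad U=c(P^3/S)^{1/2}.
\]
By the inductive hypothesis, a positive proportion of the $v_0=(\xi_0,\eta_0)\in\BB(E_0,1)$ have $z(v_0)$ $y$-friable.

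We may assume in addition that all conjugates of $z(v_0)$ are $\gg E_0^2$ in absolute value, and that the largest ideal $\fc$ of $k$ dividing $z(v_0)$ has norm $O(1)$. Indeed, with suitable constants these conditions exclude an arbitrarily small proportion of the $v_0$. For the second condition this follows from Ekedahl's sieve \cite{Ek}, because the locus $z=0$ has codimension at least two.

Each value of $z$ is now taken $O(1)$ times. To see this, note that two pairs with the same value differ by a matrix over $k$. The entries of this matrix are ratios of values of $z$ to $z(v_0)$, so they are bounded and lie in $\fc^{-1}$.

Let $\pi$ run over balanced generators, one for each principal ideal whose norm is a prime in $(P^n,(2P)^n]$. Then $\sum1/|N\pi|\asymp1/\log P$. Let $\mathcal U$ be the set of coprime pairs $(u,t)\in\OO_k^2$ all of whose conjugates have absolute value in $[U/2,U]$, so that $|\mathcal U|\asymp U^{2m}$. We define
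\[
\nu(v_0)=\#\{(\pi,u,t):(u,t)\in\mathcal U,\ \pi\mid u\xi_0+t\eta_0\}.
\]

For random $v_0$, each of these divisibility events has probability $(1+o(1))/|N\pi|$. Two of them are asymptotically independent if their primes differ. The same is true if the prime is the same and $\pi\nmid ut_1-u_1t$. As $c$ is small, $\pi\mid ut_1-u_1t$ forces $ut_1=u_1t$, which leaves $O(1)$ pairs $(u_1,t_1)$ for each $(u,t)$. Chebyshev's inequality now shows that, for all but $o(1)$ of the $v_0$,
\[
\nu(v_0)\gg|\mathcal U|/\log P\asymp P^nS^{-m}/\log P.
\]
We also discard the proportion $o(1)$ of $v_0$ for which some $\pi$ divides both entries. Each $\pi$ then contributes $O(1)$ to $\nu(v_0)$, so we may omit the $O(1)$ primes $\pi$ with $N\pi\mid Nz(v_0)$.

Given one of the remaining triples, choose $u',t'\in\OO_k$ with $u't-t'u=1$. For $j\in\OO_k$, put
\[
\eta=\frac{u\xi_0+t\eta_0}{\pi},\qquad
\xi=\pi'(u'\xi_0+t'\eta_0)-j\eta=\Big(\frac{u'\pi\pi'}{u}-j\Big)\eta-\frac{\pi'\eta_0}{u}.
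\]
Both are integral. Since $\pi\pi'\in k$, (\ref{eq:scale}) gives $z(\xi,\eta)=\pi z(v_0)$, which is $y$-friable. We have
\[
|\eta|\ll UE_0/P=c^3E,\qquad|\pi'\eta_0/u|\ll P^2E_0/U=cES.
\]
Hence $(\xi,\eta)\in\BB(E,S)$ for $\gg S^m$ values of $j$.

Each $(\xi,\eta)$ arises $O(1)$ times, even as $P$ varies. Indeed, $z(\xi,\eta)$ has $O(1)$ prime factors of the relevant size, then $\pi$ determines $v_0$ up to $O(1)$ choices, and these determine $u$, $t$ and $j$. The number of pairs constructed is therefore
\[
\gg\sum_PE_0^{2n}\,\frac{P^nS^{-m}}{\log P}\,S^m\asymp\sum_P\frac{E^{2n}S^n}{\log P}\gg|\BB(E,S)|.\qedhere
\]
\end{proof}

\subsection{The symmetric group}

Let $G=S_3$ and $S=X^\epsilon$. For each of the three involutions $\tau$, let $k_\tau$ be its cubic fixed field, and choose a nonzero $\lambda_\tau\in\OO$ with $\tau\lambda_\tau=-\lambda_\tau$. Then
\[
\ell_\tau(v)=\lambda_\tau[v,\tau v]\in\OO_{k_\tau}.
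\]
Let $g_\tau$ and $\varrho_\tau$ be as in section \ref{sec:weight} for the field $k_\tau$, with $Z$ a large constant times $SE^2$. Let $F_0(v)$ be the indicator that $z(v)$ is $y$-friable. In view of lemma \ref{lem:cubic}, (F) will follow from
\[
\EE_{v\in\BB(E,S)}F_0(v)\prod_\tau g_\tau(\ell_\tau(v))=\prod_\tau\varrho_\tau\cdot\EE_{v\in\BB(E,S)}F_0(v)+o(1).
\]

By telescoping, it suffices to consider a term in which one factor is $g_\tau-\varrho_\tau$. We apply lemma \ref{lem:concat} with $\omega=\eta$, $x=\xi$ and $\ell_\omega=\ell_\tau(\cdot,\eta)$. Each of the other factors is a function of $[v,\sigma v]$ for some $\sigma$ with $\tau\notin\langle\sigma\rangle$. Choose $u_\sigma\in\OO$ fixed by $\sigma$ but not by $\tau$. That factor is then invariant under $\xi\mapsto\xi+tu_\sigma\eta$, for $t\in\ZZ$ with $|t|\leq S$. The corresponding polynomial is
\[
D(t,\eta)=t\,\eta\,\tau(\eta)\,\lambda_\tau(u_\sigma-\tau u_\sigma).
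\]
Its monomials have size $SE^2$. Its values span $k_\tau$, because the norms $\eta\,\tau(\eta)$ do. This gives conditions (2) and (3).

Outside a small proportion of the $\eta$, all conjugates of $\eta$ are $\gg E$ in absolute value, and the largest ideal $\fc$ of $k_\tau$ dividing $\eta$ has norm $O(1)$. Two values of $\xi$ with the same image then differ by $s\eta$, with $s\in\fc^{-1}$ and $|s|\ll S$. Each fibre has $\ll S^3\asymp Z^{-3}(SE)^6$ points, which is condition (1). This proves (F) for $S_3$.

\subsection{Cyclic quartic fields}

Here we prove (F) with $\epsilon'=0$. The Pl\"ucker relation converts the problem into one of counting orthogonal pairs of vectors in $\ZZ^3$. Bilinear sums of this kind appear in Heath-Brown's work on $x^3+2y^3$ \cite{HB2}, and bilinear methods were brought to the factorization of quartic index forms by Dartyge and Maynard \cite{DM}. We begin with a count of reduced bases.

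\begin{lemma}\label{lem:basis}
Let $d\geq3$ and $W,Y\geq1$. All but $O(W^d/Y^2)$ of the decomposable vectors in $\bigwedge^2\ZZ^d$ of length at most $W$ can be written as $\xi\wedge\eta$ with $\xi,\eta\in\ZZ^d$ and $|\xi|,|\eta|\leq YW^{1/2}$.
\end{lemma}

\begin{proof}
Write the vector as $\xi\wedge\eta$, where $\eta,\xi$ is a reduced basis of a lattice of rank two. Then $\xi$ lies in a cylinder about $\eta$ of length $O(|\eta|)$ and radius $O(W/|\eta|)$. If $|\xi|>YW^{1/2}$, then $|\eta|\ll W^{1/2}/Y$. Now sum $|\eta|(W/|\eta|)^{d-1}$ over these $\eta$.
\end{proof}

Let $\theta\in\OO$ generate the quartic field $K$, with conjugates $\theta_1,\dots,\theta_4$. Let $L$ be the $\QQ$-algebra of Galois-equivariant functions on the six unordered pairs $\{a,a'\}$. Let $R$ be the corresponding algebra for the three partitions of $\{1,2,3,4\}$ into two pairs. Both are products of number fields, and $L$ is quadratic over $R$, with relative norm $\Nm$. The formula
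\[
z_{\{a,a'\}}=\frac{\xi_a\eta_{a'}-\xi_{a'}\eta_a}{\theta_a-\theta_{a'}}
\]
defines a linear isomorphism $\bigwedge^2K\to L$, and $\Delta(\xi,\eta)$ is a constant multiple of $(Nz)^2$.

By the Pl\"ucker relation, $z$ corresponds to a decomposable vector exactly when $\ell(\Nm z)=0$. Here $\ell$ is a rational multiple of $\mathrm{Tr}_{R/\QQ}(\omega\,\cdot)$, and $\omega\in R^\times$ is given by
\[
\omega_{12|34}=\big((\theta_1-\theta_3)(\theta_1-\theta_4)(\theta_2-\theta_3)(\theta_2-\theta_4)\big)^{-1}
\]
and its permutations. We normalize $\ell$ so that $\ell(\OO_R)=\ZZ$. Taking $(\xi,\eta)=(\theta,1)$ shows that $\ell(1)=0$.

A fixed multiple of $\OO_L$ lies in the image of $\bigwedge^2\OO$. So by lemma \ref{lem:basis}, with $d=4$ and $Y$ a large constant, (F) follows from the next proposition.

\begin{proposition}
For small fixed $\epsilon>0$ and large $W$, there are $\gg_\epsilon W^4$ elements $z\in\OO_L$ that are $W^{3\epsilon}$-friable and satisfy $|z|\ll W$ and $\ell(\Nm z)=0$.
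\end{proposition}

\beg{proof}
Put $Q=W^{\epsilon/30}$ and $Y=Q^{1/300}$. Let $L_1,\dots,L_s$ be the field factors of $L$. A \emph{size} is a tuple $H=(H_1,\dots,H_s)$ of powers of two, regarded as an element of $L\otimes\RR$.

Consider the principal ideals whose norm is squarefree with all prime factors in $(Q,W^\epsilon]$, and whose $i$th component has norm in $(H_i^{d_i},(2H_i)^{d_i}]$, where $d_i=[L_i:\QQ]$. Let $\mcR(H)$ contain one generator of each, chosen to be balanced in every factor. By the prime ideal theorem for principal ideals,
\[
|\mcR(H)|\gg N(H)(\log W)^{-s}\qquad(W^{1/4}\leq H_i\leq W).
\]

Fix a size $H$ with $W^{5/8}\leq H_i\leq YW^{5/8}$. There are $\gg(\log W)^s$ of these. Let $\mcR'$ be the union of the sets $\mcR(H')$ with $Q^3\leq W/(H_iH_i')\leq Q^4$ for all $i$. Then $\varrho=\sum_{\pi\in\mcR'}1/|N\pi|$ satisfies $1\ll\varrho\ll W^{o(1)}$.

Let $\phi\geq0$ be a smooth, compactly supported function on $(L\otimes\RR)^\times$. We choose it to be positive on a fixed compact set that contains $H/\kappa$ for every $\kappa\in\mcR(H)$. For $b\in\OO_R$ define
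\[
\beta(b)=\sum_{\pi\in\mcR'}\ \sum_{\substack{\nu\in\OO_L\\ \Nm(\pi\nu)=b}}\phi(\pi\nu H/W).
\]
By the divisor bound, $\beta\ll W^{o(1)}$. Let $\Pi_\kappa=\{b\in\OO_R:\ell(b\Nm\kappa)=0\}$. We will show that
\begin{equation}\label{eq:incidence}
\sum_{\kappa\in\mcR(H)}\ \sum_{b\in\Pi_\kappa}\beta(b)\gg W^4(\log W)^{-s}.
\end{equation}
This suffices. Each term gives an element $z=\kappa\pi\nu$ of the required kind, because $N\nu\ll Q^{24}$. Moreover, each $z$ has $O(1)$ prime factors of norm greater than $Q$, so it arises $O(1)$ times as $H$ varies.

\emph{A model for $\beta$.} Normalize Haar measures so that $\OO_L$ and $\OO_R$ have covolume one. The norm is a submersion on $(L\otimes\RR)^\times$. It therefore pushes $\phi(y)\,dy$ forward to $\Psi(b)\,db$, where $\Psi\geq0$ is smooth and compactly supported in $(R\otimes\RR)^\times$. Put $B=\Nm(W/H)$, whose entries lie in $[W^{3/4}Y^{-2},W^{3/4}]$, and define
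\[
\beta^\sharp(b)=\varrho\,\Psi(b/B)\sum_{\ord\chi\leq Q}\gamma(\chi)\chi(b),\qquad
\gamma(\chi)=\EE_{\nu\bmod\ord\chi}\ \overline{\chi(\Nm\nu)}.
\]

Squaring the Gauss sum shows that $|\gamma(\chi)|^2$ is at most the density of those $\nu$ with $\mathrm{Tr}_{L/R}(\nu\OO_L)\subset\fd_\chi$. Hence $\gamma(\chi)\ll1/N\fd_\chi$. At primes that are unramified in $L$ every local unit is a norm, and at the other primes the units close to $1$ are squares. So lemma \ref{lem:ramanujan} applies, and $\beta^\sharp\ll W^{o(1)}$.

We use lemma \ref{lem:sampling} in dimension $3$, with
\[
E_1=E_2=E_3=E=Y^5W^{5/8},\qquad T=Y^6W^{1/8}.
\]
Consider a point $a/q+\alpha$ of $\mathfrak M$, so that $|\alpha|\leq QW^{-3/4}$, and let $\chi(b)=e(a\cdot b/q)$. Each $\pi$ is invertible modulo $q\leq Q$. The function
\[
\nu\mapsto\phi(\pi\nu H/W)\,e(-\alpha\cdot\Nm(\pi\nu))
\]
varies on a scale of at least $Q^2$. Poisson summation in $\nu$ thus gives
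\[
\hat\beta(a/q+\alpha)=\varrho\,\gamma(\chi)\int\Psi(b/B)e(-\alpha\cdot b)\,db,
\]
with an error smaller than $N(B)$ by any power of $Q$. Poisson summation in $b$ gives the same expression for $\widehat{\beta^\sharp}$. So the lemma applies to $W^{-o(1)}(\beta-\beta^\sharp)$.

\emph{The planes $\Pi_\kappa$.} The norm of $\Nm\kappa$ is squarefree and has only large prime factors. The linear form $b\mapsto\ell(b\Nm\kappa)$ is therefore primitive. Its coefficient vector has length between constant multiples of $W^{5/4}$ and $Y^2W^{5/4}$, and each such vector comes from $O(1)$ values of $\kappa$.

By lemma \ref{lem:basis} with $d=3$, the lattice $\Pi_\kappa$ has a basis $\xi,\eta$ with $|\xi|,|\eta|\leq E$, except for $O(W^{15/4}Y^{-2})$ values of $\kappa$. This is a negligible part of $\mcR(H)$, and we discard it. For the other $\kappa$, each $b\in\Pi_\kappa$ with $|b|\ll W^{3/4}$ has the form $u\xi+t\eta$ with $|u|,|t|\leq T$. Hence
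\begin{equation}\label{eq:error}
\sum_\kappa\Big|\sum_{b\in\Pi_\kappa}(\beta-\beta^\sharp)(b)\Big|\ll W^{o(1)}E^6T^2Q^{-1/5}=W^{4+o(1)}Y^{42}Q^{-1/5}\ll W^4Q^{-1/20}.
\end{equation}

To sum $\beta^\sharp$ over $\Pi_\kappa$ we use Poisson summation once more. Since $W^{3/4}Y^{-2}/E\geq Q^2$, only the characters that are trivial on $\Pi_\kappa$ contribute. These are $b\mapsto e(j\ell(b\Nm\kappa)/q)$, with $q\leq Q$ and $(j,q)=1$. As $\kappa$ is invertible modulo $q$, the sum of their coefficients is
\[
\mathfrak S(Q)=\sum_{q\leq Q}\ \sum_{\substack{j\bmod q\\ (j,q)=1}}\EE_{\nu\bmod q}\ e\Big(-\frac{j\,\ell(\Nm\nu)}{q}\Big).
\]
This is the truncated singular series of a fixed nondegenerate quadratic form in six variables, so it converges to a positive limit; see for example \cite{HB3}. Up to a negligible error,
\[
\sum_{b\in\Pi_\kappa}\beta^\sharp(b)=\varrho\,\mathfrak S(Q)\,\frac{N(B)}{W^2}\int\Psi(y)\,\delta_0\big(\ell(y\Nm(\kappa/H))\big)\,dy,
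\]
where $\delta_0$ is the Dirac measure.

Because $\ell(1)=0$, the plane of integration passes through $y=\Nm(H/\kappa)$. This point lies in a fixed compact set on which $\Psi$ is positive, so the integral is $\gg1$. Summing over $\kappa$, and using $N(H)N(B)=W^6$, we obtain a main term $\gg W^4(\log W)^{-s}$. Together with (\ref{eq:error}), this proves (\ref{eq:incidence}).
\end{proof}

This completes the proof of theorem \ref{thm:main}.

\end{document}
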